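\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[colorlinks,citecolor=red]{hyperref}
\calclayout
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}

\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Gn}{G_{\mathrm{n}}}
\newcommand{\Gf}{G_{\mathrm{f}}}
\newcommand{\lap}{\lessapprox}
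\newcommand{\gap}{\gtrapprox}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\arccosh}{arccosh}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{The mobility edge of the quantum random energy model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Agmon estimates confine an eigenvector of a real symmetric $Z$-matrix to the union of the wells of an effective potential, but they do not decide whether it occupies one well or resonates among many. We settle this question for the quantum random energy model, the $Z$-matrix describing $N$ spins with independent Gaussian configuration energies in a transverse field $\Gamma$. For every $\Gamma>0$ the model has a sharp mobility edge at energy $-\eps_cN$, where $\eps_c^2=h\big(\frac{1-\eps_c/\Gamma}{2}\big)$ and $h$ is the binary entropy. A typical configuration below the edge is asymptotically an eigenvector, and stays frozen for all time. A typical configuration of negative energy density above the edge spreads over exponentially many eigenvectors, though over exponentially fewer than the number of states at its energy. Consequently, for $\Gamma\le1$ the eigenvectors in the Gibbs ensemble have a localization transition at an explicit temperature where the free energy is analytic.
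\end{abstract}

\maketitle

\section{Introduction: history and motivation}

Agmon's method \cite{Agmon} shows that an eigenfunction of a Schr\"odinger operator decays exponentially where the potential exceeds the energy. The theory of the localization landscape \cite{FM,ADFJM} extends this principle by replacing the potential with an effective one. Filoche, Mayboroda and Tao \cite{FMT} found that it applies to every real symmetric $Z$-matrix $A$, that is, to every real symmetric matrix with non-positive off-diagonal entries. Given a positive vector $u$, an eigenvector of energy $E$ decays away from the wells $\{Au/u\le E\}$. They pointed to many-body systems, following \cite{BLG}, as a setting where such localization might explain why a system stays frozen out of equilibrium.

An estimate of this type leaves open two very different possibilities.
\begin{itemize}
\item[(i)] (Localization) The eigenvector occupies one well, and a state prepared in that well remains there forever.
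\item[(ii)] (Resonant delocalization) The eigenvector is shared among many distant wells, and a state prepared in one of them eventually leaves it.
\end{itemize}
In a many-body system the number of wells and the inverse of the tunnelling amplitude are both exponential in the number of particles. Either possibility can therefore occur, and the energy that separates them is the \emph{mobility edge}. It has been proposed that mobility edges can be read off from the percolation of the wells \cite{FPDM}; see \cite{TCT} for the limits of this proposal on trees. The following example has long served as the test case for the many-body question.

\begin{example}[Quantum random energy model]\label{qrem}
Let $Q=\{-1,1\}^N$, with Hamming distance $|x-y|$, and fix $\Gamma>0$. The quantum random energy model (QREM) is the $Z$-matrix
\[
H=T+U\quad\text{on }\ell^2(Q),\qquad (T\psi)(x)=-\Gamma\sum_{|y-x|=1}\psi(y),
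\]
where the diagonal entries $U(x)$ are independent centered Gaussians of variance $N$. Its free energy was computed by Goldschmidt \cite{Gold}, and rigorously by Manai and Warzel \cite{MW1}. Using a forward-scattering approximation, Laumann, Pal and Scardicchio \cite{LPS} predicted a mobility edge near the energy $-\Gamma N$ for small $\Gamma$; see also \cite{BLPS}. Later work \cite{BL,FFI,SKBINA,BFSTV} counted resonances between deep configurations and predicted a phase in which eigenvectors are extended but not ergodic. The proposed phase boundaries depend on the approximation used. On the rigorous side, Manai and Warzel \cite{MW2} proved localization for $\Gamma<\sqrt{2\log2}$ in a small range of energy densities above the ground state. For $\Gamma>\sqrt{2\log 2}$ they proved that the lowest eigenvectors, which are then perturbations of those of $T$, are delocalized.
\end{example}

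Mobility edges have been located rigorously on trees and random regular graphs of large degree \cite{AL,LL}, and a spin chain whose dynamics reduces to trees is constructed in \cite{JWAP}. Localization at all low energy densities is known for Hamiltonians built from classical codes \cite{YNL}. For disordered chains there are Imbrie's conditional theorem \cite{Imbrie}, the absence of normal conduction \cite{DGHP}, and localization in fixed energy intervals \cite{EK}. For the QREM, to our knowledge, neither the position of the edge nor the existence of the non-ergodic extended phase had been proved.

This paper proves both, for every $\Gamma>0$. The edge turns out to be determined exactly by an Agmon distance: it is the energy at which the decay governed by that distance ceases to compensate for the number of wells.

\section{Main results}

Write $h(r)=-r\log r-(1-r)\log(1-r)$. Let $\mathfrak g(w)=\log|w+\sqrt{w^2-1}|\ge0$ be the Green function of $\mathbb C\setminus[-1,1]$ with pole at infinity. It is continuous on $\mathbb C$, vanishes on $[-1,1]$, and equals $\arccosh|w|$ at the other real points. Since $-H$ has the same law as $H$ up to conjugation by a diagonal matrix of signs, we only consider negative energies $-\eps N$.

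\begin{definition}[Distance]\label{distance}
For $\eps\in\mathbb C$ and $0\le r\le1$, put
\[
\rho_\eps(r)\coloneqq\int_0^{\min(r,1/2)}\mathfrak g\Big(\frac{\eps}{2\Gamma\sqrt{t(1-t)}}\Big)\,dt,\qquad
\tau_\eps\coloneqq\frac h2+\rho_\eps,\qquad \ell_\eps\coloneqq\frac h2-\rho_\eps .
\]
Put $b(\eps)\coloneqq h\big(\frac{1-\eps/\Gamma}2\big)$ for $0\le\eps\le\Gamma$, and $b(\eps)\coloneqq0$ for $\eps>\Gamma$. The \emph{critical energy density} $\eps_c\in(0,\Gamma)$ is the unique positive solution of
\begin{equation}\label{edge}
b(\eps_c)=\eps_c^2 .
\end{equation}
\end{definition}

We record some elementary properties. The integrand is nondecreasing in $\eps>0$ and equals $h'(t)/2$ when $\eps=\Gamma$. Hence $\ell_\eps\le0$ for $\eps\ge\Gamma$. For $0<\eps<\Gamma$ we have $\tau_\eps'\ge\ell_\eps'>0$ on $(0,\frac12)$, and $\rho_\eps$ increases strictly up to the \emph{turning point} $r_*=\frac12(1-\sqrt{1-\eps^2/\Gamma^2})$, after which it is constant. Differentiation under the integral gives $\partial_\eps\rho_\eps(\frac12)=\frac1{4\Gamma}\log\frac{\Gamma+\eps}{\Gamma-\eps}$, so that $2\rho_\eps(\frac12)=\log2-b(\eps)$ in this range. Thus for all $\eps>0$,
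\begin{equation}\label{maxell}
\max_{0\le r\le1}\ell_\eps(r)=b(\eps)/2 .
\end{equation}
For $0<\eps<\eps_c$ we can therefore define the \emph{resonance radius} $r_0\in(0,\frac12)$ and an exponent $\cD(\eps)$ by
\begin{equation}\label{r0}
\ell_\eps(r_0)=\eps^2/2,\qquad \cD(\eps)\coloneqq\log2-h(r_0).
\end{equation}
The function $\cD$ is continuous and satisfies $0<\cD(\eps)<\log2-\eps^2$. It equals $b(\eps)-\eps^2$ when $r_0\ge r_*$, and in particular near $\eps_c$.

Informally, $e^{-N\tau_\eps(r)}$ is the tunnelling amplitude over a distance $rN$, and $e^{N\ell_\eps(r)}$ is its sum over a sphere. The configurations of energy about $-\eps N$ have density $e^{-N\eps^2/2}$. So $r_0N$ is the distance at which one expects the first resonance, and \eqref{edge} says that this distance reaches $N/2$. Counting arguments of this kind appear in \cite{BL,FFI,SKBINA}; our contribution is to prove that the count gives the true edge.

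\begin{definition}[Typical eigenvectors]\label{typical}
Fix $x_0\in Q$ and condition on $U(x_0)=-\eps N$. The spectrum of $H$ is almost surely simple. Choose a real normalized eigenvector $\psi$ at random, with probability $\psi(x_0)^2$. A property of $\psi$ holds \emph{typically for $\eps\in\cI$} if the probability that it fails, integrated over $\eps\in\cI$, tends to zero as $N\to\infty$.
\end{definition}

Thus $\psi$ is the outcome of measuring the energy of the configuration $x_0$. We write $e_x$ for the basis vectors of $\ell^2(Q)$, and $\|\psi\|_{x,d}$ for the $\ell^2$ norm of $\psi$ on the sphere $\{y:|y-x|=d\}$.

\begin{theorem}[Mobility edge]\label{main}
Let $\Gamma>0$ and let $\cI\subset(0,\infty)\setminus\{\eps_c\}$ be a compact interval. There are $C,c>0$ such that, for every $\zeta>0$, the following hold typically for $\eps\in\cI$.
\begin{itemize}
\item[(i)] (Localization) If $\cI\subset(\eps_c,\infty)$, then $\psi(x_0)^2\ge1-C/N$, and
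\[
\|\psi\|_{x_0,d}\le e^{-N\rho_\eps(d/N)+\zeta N}+e^{-cN}\qquad(0\le d\le N).
\]
\item[(ii)] (Delocalization) If $\cI\subset(0,\eps_c)$, then
\[
\sum_{|y-x_0|\le cN}\psi(y)^2\le e^{-cN}.
\]
\item[(iii)] (Non-ergodicity) If $\cI\subset(0,\eps_c)$, then $\psi(x_0)^2\ge e^{-N(\cD(\eps)+\zeta)}$.
\end{itemize}
\end{theorem}

The same transition is seen when eigenvectors are selected by their energy alone.

\begin{corollary}[Transition in the Gibbs ensemble]\label{gibbs}
Let $\cI\subset(0,\sqrt{2\log2})\setminus\{\eps_c\}$ be a compact interval on which $\log\cosh(\beta\Gamma)<\beta^2/2$; this is automatic if $\Gamma\le1$. Without conditioning $U$, choose a normalized eigenvector $\psi$, of eigenvalue $E_\psi$, with probability $e^{-\beta E_\psi}/\tr e^{-\beta H}$. There are $C,c>0$ such that, for every $\zeta>0$, the probability that the following fails, integrated over $\beta\in\cI$, tends to zero.
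\begin{itemize}
\item[(i)] If $\beta>\eps_c$, then $\max_x\psi(x)^2\ge1-C/N$.
\item[(ii)] If $\beta<\eps_c$, then at least $1-\zeta$ of the mass of $\psi^2$ lies on configurations $x$ with $e^{-N(\cD(\beta)+\zeta)}\le\psi(x)^2\le e^{-cN}$.
\end{itemize}
\end{corollary}

Before turning to the proofs we comment on these statements.

{\bf Freezing.} In case (i) of Theorem \ref{main}, the return amplitude satisfies $|\langle e_{x_0},e^{-itH}e_{x_0}\rangle|\ge1-2C/N$ for all $t$. The long-time average of $|e^{-itH}e_{x_0}(y)|^2$ is $\sum_\psi\psi(x_0)^2\psi(y)^2$. So in case (ii) the time-averaged probability of being within distance $cN$ of $x_0$ tends to zero. Since $\eps_c<\sqrt{\log2}$, while $\min U\sim-N\sqrt{2\log2}$, configurations of both kinds are present for every $\Gamma$.

{\bf The extended phase.} There are about $e^{N(\log2-\eps^2/2)}$ configurations at energy density $-\eps$. The eigenvectors in Corollary \ref{gibbs}(ii) are carried by exponentially fewer configurations than this, and the exponent $\cD$ vanishes continuously at the edge. The transition leaves no trace in the free energy, since $\frac1N\log\tr e^{-\beta H}\to\log2+\beta^2/2$ throughout the range of the corollary \cite{MW1}.

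{\bf Comparison with the effective potential.} With $u\equiv1$, the effective potential of \cite{FMT} is $U-\Gamma N$. Its wells at energy $-\eps N$ are exponentially rare if $\eps>\Gamma$, and fill almost all of $Q$ if $\eps<\Gamma$. Localization survives strictly beyond this threshold. As $\Gamma\to0$ we have $\eps_c/\Gamma\to1$, in agreement with \cite{LPS}, whereas $\eps_c\to\sqrt{\log2}$ as $\Gamma\to\infty$.

{\bf What is not proved.} Our statements allow an exceptional set of energy densities whose measure tends to zero, and they say nothing at $\eps=0$ or $\eps=\eps_c$. We expect $\cD$ to be the exact exponent in (iii), but we do not prove this.

The proof has three parts. In Section \ref{tunnel} we remove the deep wells and find the tunnelling amplitudes in the remaining disordered medium. In Section \ref{wells} we restore the wells and obtain upper bounds. In Section \ref{deloc} we show that resonances do occur. The main difficulty there is that the other wells might screen the tunnelling between two given ones.

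\section{Tunnelling between the wells}\label{tunnel}

Until the end of Section \ref{deloc} we fix $\Gamma,\eps_0>0$ and $0<\delta<\min(\eps_0,1)/10$. Constants may depend on these parameters. We take $N$ large, and $o(\cdot)$ refers to $N\to\infty$. Let $I\subset I'$ be the intervals centered at $-\eps_0N$ with half-lengths $\delta N$ and $2\delta N$. Put
\[
E_1=-(\eps_0-4\delta)N,\qquad p=\PP(U(x)<E_1).
\]
We construct $U$ as follows, independently at each site. Sample $V(x)$ from the law of $U(x)$ conditioned on $U(x)\ge E_1$. With probability $1-p$ set $U(x)=V(x)$; otherwise sample $U(x)$ afresh, conditioned on $U(x)<E_1$. Write
\[
W=U-V,\qquad H_0=T+V,\qquad G_0(z)=(H_0-z)^{-1},\qquad G(z)=(H-z)^{-1}.
\]

As in \cite{MW1,MW2}, we use the fact that large values of the potential are isolated. Let $\cL=\{x:|V(x)|>N^{2/3}\}$, and call $V$ \emph{sparse} if every ball of radius $2$ contains at most $N$ points of $\cL$. This fails with probability at most $2^N(4N^2e^{-N^{1/3}/2})^N\le e^{-cN^{4/3}}$. For sparse $V$, the row sums of $1_\cL T^21_\cL$ are at most $3\Gamma^2N$, so
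\begin{equation}\label{sparse}
\|T1_\cL\|\le2\Gamma\sqrt N .
\end{equation}

We begin with an Agmon estimate. In the language of \cite{FMT}, it uses the vector $u(y)=\binom N{|y-x|}^{-1/2}$, whose effective potential has a single large well around the equator $|y-x|=N/2$.

\begin{lemma}[Agmon estimate]\label{agmon}
Fix $A,\xi>0$. Let $V$ be sparse, and let $z\notin\spec H_0$ satisfy $|z|\le AN$ and $\min_y|V(y)-z|\ge\xi N$. Put $\eps=|\Re z|/N$. Then, uniformly in $V,z,x,d$,
\begin{equation}\label{ag1}
\|G_0(z)e_x\|_{x,d}\le(1+\|G_0(z)\|)\,e^{-N\rho_\eps(d/N)+o(N)} .
\end{equation}
If $z=E\in I'$, then also, with $(\cdot)_-$ denoting the negative part,
\begin{gather}
\|(G_0e_x)_-\|\le\|G_0\|\,e^{-N\rho_\eps(1/2)+o(N)},\label{ag2}\\
\|(V(x)-E)G_0e_x-e_x\|\le CN^{-1/2}+|V(x)-E|\,\|G_0\|\,e^{-cN}.\label{ag3}
\end{gather}
\end{lemma}

\begin{proof}
Fix a small $\zeta>0$. We may assume that $\eps>2\zeta$, because $\rho_{2\zeta}(\frac12)\to0$ as $\zeta\to0$. Let $a_d=\Gamma\sqrt{(d+1)(N-d)}$, and let $D\le N/2$ be the largest integer such that $2a_d\le(\eps-\zeta)N$ for all $d<D$. On the ball $B$ of radius $D$ about $x$, define a function of the distance to $x$ by
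\[
\phi(d)=\sum_{j<d}\min\Big(\frac1\zeta,\ \arccosh\frac{(\eps-\zeta)N}{2a_j}\Big).
\]
A subscript $B$ denotes the restriction of a matrix to $B$. The symmetric part of $e^\phi T_Be^{-\phi}$ has entries $-\Gamma\cosh(\phi(d+1)-\phi(d))$ on the edges between the spheres of radii $d$ and $d+1$. Schur's test with the vector $u$ above bounds its norm by
\[
\max_d\big[a_d\cosh(\phi(d+1)-\phi(d))+a_{d-1}\cosh(\phi(d)-\phi(d-1))\big]\le(\eps-\zeta)N,
\]
where the terms for absent edges are omitted.

Delete from $e^\phi(H_0-z)_Be^{-\phi}$ the off-diagonal entries with an index in $\cL$. By \eqref{sparse}, this is a change of norm at most $4e^{1/\zeta}\Gamma\sqrt N$. The resulting matrix is diagonal on $B\cap\cL$, with entries of modulus at least $\xi N$. On $B\setminus\cL$ its Hermitian part is definite, with eigenvalues of modulus at least $\zeta N-N^{2/3}$. Hence $G_B=((H_0-z)_B)^{-1}$ exists, and
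\[
\|e^\phi G_Be^{-\phi}\|\le C_\zeta/N .
\]
The same argument with $\phi=0$ gives $\|G_B\|\le C_\zeta/N$. By the resolvent identity,
\begin{equation}\label{geom}
\|G_0e_x-G_Be_x\|=\|G_01_{B^c}TG_Be_x\|\le C_\zeta\Gamma\,\|G_0\|\,e^{-\phi(D)}.
\end{equation}
The Riemann sum $\phi(\min(d,D))/N$ approximates $\rho_\eps(d/N)$ uniformly, as $N\to\infty$ and then $\zeta\to0$. This proves \eqref{ag1}.

If $z=E\in I'$, then $V-E\ge2\delta N$, and the argument with $\phi=0$ shows that $(H_0-E)_B$ is positive definite. It is therefore an $M$-matrix, and $G_B$ has non-negative entries. So \eqref{ag2} follows from \eqref{geom}. Finally, $(V(x)-E)G_Be_x-e_x=-G_BTe_x$ and $\|Te_x\|=\Gamma\sqrt N$. Together with \eqref{geom} for one fixed $\zeta$, this gives \eqref{ag3}.
\end{proof}

When $\eps_0<\Gamma$, the matrix $H_0$ has exponentially many eigenvalues in $I'$, and the factor $\|G_0\|$ could ruin \eqref{ag1}. The next lemma shows that these eigenvalues lie in narrow bands.

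\begin{lemma}[Narrow bands]\label{bands}
The set $\mathcal B=\{E\in I':\dist(E,\spec H_0)\le2/N\}$ has expected Lebesgue measure at most $C$.
\end{lemma}

\begin{proof}
Let $P$ be the spectral projection of $T$ onto $(-\infty,-\delta N]$. Fix $E\in I'$, and put $z=E+2i/N$ and $F=P\Im G_0(z)P$.

We first show that $F$ detects the spectrum. Let $V$ be sparse, and let $\psi$ be a normalized eigenvector of $H_0$ whose eigenvalue $\lambda$ satisfies $|\lambda-E|\le2/N$. From $(V-\lambda)1_\cL\psi=-1_\cL T\psi$ and \eqref{sparse} we get $\|1_\cL\psi\|^2\le C/N$. Hence $\langle\psi,V\psi\rangle\ge-2N^{2/3}$, and
\[
-\delta N-\Gamma N\|P\psi\|^2\le\langle\psi,T\psi\rangle\le-2\delta N .
\]
It follows that $\|F\|\ge N\|P\psi\|^2/4\ge\delta N/(4\Gamma)$.

Next we show that $F$ is concentrated. Put $w_x=PG_0(z)e_x$. Hoeffding's inequality gives $\|Pe_y\|^2=2^{-N}\operatorname{rank}P\le e^{-\delta^2N/(2\Gamma^2)}$. Choose $r\in(0,\frac12)$ with $h(r)<\delta^2/(8\Gamma^2)$. The part of $G_0(z)e_x$ within distance $rN$ of $x$ has $\ell^1$ norm at most $Ne^{Nh(r)}$. For sparse $V$, the rest is exponentially small in $\ell^2$, by \eqref{ag1}. So $\max_x\|w_x\|\le e^{-cN}$ for sparse $V$.

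Write $V(x)=\Xi(g_x)$, with $g_x$ independent standard Gaussians and $\Xi$ increasing. Since the Gaussian hazard rate is increasing, $\Xi'\le\sqrt N$. We have $\partial F/\partial g_x=-\Xi'(g_x)\Im(w_xw_x^{\mathsf T})$, and therefore
\[
\sum_x\Big(\frac{\partial F}{\partial g_x}\Big)^2\le N\sum_x\|w_x\|^2\Re(w_xw_x^*)\le N^3\max_x\|w_x\|^2 ,
\]
where real and imaginary parts are taken entrywise. For a symmetric matrix $F$ that is a smooth Lipschitz function of a standard Gaussian vector, the Maurey--Pisier inequality \cite{Pisier} and the noncommutative Khintchine inequality \cite{LP,Buchholz} give
\[
\EE\tr(F-\EE F)^{2q}\le(Cq)^q\,\EE\tr\Big(\sum_x(\partial F/\partial g_x)^2\Big)^q\qquad(q=1,2,\dots).
\]
The right side is at most $(Cq)^q2^N\big[(N^3e^{-2cN})^q+N^{5q}e^{-cN^{4/3}}\big]$. Taking $q$ to be a large constant, we obtain $\PP(\|F-\EE F\|>1)\le e^{-N}$.

By symmetry, $\EE F(x,y)$ depends only on $|x-y|$. So $\EE F$ is a scalar $m_k(E)\ge0$ on each of the $N+1$ eigenspaces of $T$, and $\int m_k(E)\,dE\le\pi$ by the spectral theorem. The set of $E$ where $\|\EE F\|\ge\delta N/(8\Gamma)$ thus has measure at most $C$. For all other $E\in I'$ we have shown that $\PP(E\in\mathcal B)\le2e^{-N}$.
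\end{proof}

Call $V$ \emph{regular} if it is sparse, $\max|V|\le2N$, and $|\mathcal B|\le\sqrt N$. This has probability $1-o(1)$. For regular $V$ the Agmon estimate is sharp at most points and most energies. The proof is a form of Herman's subharmonicity argument \cite{Herman}. It rests on the fact that the leading term of $G_0(x,y;z)$ at $z=\infty$ does not depend on $V$.

\begin{lemma}[Sharpness of the Agmon estimate]\label{sharp}
Uniformly in regular $V$, $x\in Q$ and $d\le N/2$,
\[
\frac1N\int_I\Av_{y:|y-x|=d}\Big|\frac1N\log|G_0(x,y;E)|+\tau_{|E|/N}(d/N)\Big|\,dE=o(1).
\]
\end{lemma}

\begin{proof}
Put $r=d/N$, and
\[
v_y(w)=\frac1N\log|Nw\,G_0(x,y;Nw)|+\tau_w(r),\qquad v=\Av_yv_y .
\]
Let $K=[-A,A]$ with $A=\Gamma+\eps_0+3$. As $z\to\infty$ we have $|G_0(x,y;z)|\sim d!\,\Gamma^d|z|^{-d-1}$, since there are $d!$ shortest paths from $x$ to $y$. As $w\to\infty$ we have $\mathfrak g(w)-\log|2w|\to0$, and so $\tau_w(r)-r\log(|w|/\Gamma)\to-\int_0^r\log t\,dt$. Thus $v$ is subharmonic outside $K$, including at infinity, and
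\begin{equation}\label{infty}
v(\infty)=\frac1N\log\frac{d!}{N^d}-\int_0^r\log t\,dt\ge0 .
\end{equation}
Wherever Lemma \ref{agmon} applies to $z=Nw$, Jensen's inequality gives
\begin{equation}\label{plus}
\begin{split}
\Av_y(v_y)_+&\le\frac1{2N}\log\big(1+\Av_ye^{2Nv_y}\big)\\
&\le\frac1N\log(1+\|G_0(Nw)\|)+|\rho_w(r)-\rho_{\Re w}(r)|+o(1).
\end{split}
\end{equation}
The middle term tends to zero with $\Im w$, uniformly in $r$. Apply \eqref{plus} on the curve $\dist(w,K)=\xi$, use the maximum principle, and let $\xi\to0$. This shows that $v\le o(1)$ uniformly outside any fixed neighborhood of $K$. By \eqref{infty} and the sub-mean-value inequality on $\{\dist(w,K)>\delta\}$, there is then a point $w_0\in I/N+i\delta$ with $v(w_0)\ge-o(1)$.

Now consider the rectangle $\Omega=I'/N+i[0,2\delta]$, on which \eqref{plus} holds away from the poles. The integral of $v_+$ over the three non-real sides is $o(1)$. Indeed, we can use the bound just proved at heights above $\xi$, and \eqref{plus} with $\|G_0(z)\|\le1/\Im z$ below. On the real side, $\|G_0(E)\|\le N$ outside $\mathcal B$, and $|\{E:\|G_0(E)\|>t\}|\le2^{N+1}/t$. Hence $\int_{I'}\log(1+\|G_0(E)\|)\,dE=O(N^{3/2})$, and
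\begin{equation}\label{plus2}
\int_{I'/N}\Av_y(v_y)_+\,dw=o(1).
\end{equation}
The harmonic measure of $\Omega$ from $w_0$ has a density that is bounded above on $\partial\Omega$ and bounded below on $I/N$. The singularities of $v$ on $\partial\Omega$ are logarithmic, so the sub-mean-value inequality at $w_0$ applies and gives $\int_{I/N}v_-=o(1)$. Since $\Av_y|v_y|=2\Av_y(v_y)_+-v$, the lemma follows from \eqref{plus2}.
\end{proof}

\section{Restoring the wells}\label{wells}

From now on $\rho,\tau,\ell,r_0,r_*,\cD$ without further indication refer to $\eps_0$. We write $X\lap Y$ if $X\le e^{\iota N}Y$ for all large $N$, where $\iota=\iota(\delta)\to0$ as $\delta\to0$. We write $X\approx Y$ if $X\lap Y\lap X$. Put $s=1-\delta$. Thus $p\approx e^{-N\eps_0^2/2}$, and $Y^s\approx Y$ if $|\log Y|/N$ is bounded independently of $\delta$ and $N$.

Divide $I$ into equal intervals $J$ with length between $\frac1{4N}$ and $\frac1{2N}$. Call $J$ \emph{good} if its center $E_J$ is at distance more than $1/N$ from $\spec H_0$. The other intervals lie in $\mathcal B$. In this section we fix a regular $V$ and a good $J$, and write $\EE_J$ for the average over $W$ and over $E\in J$. All bounds are uniform in $V$ and $J$. Resolvents are evaluated at $E$. Since $s<1$, we have $\EE_J\|G\|^s<\infty$.

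Expand $G_0(E)=\sum_{j\ge0}C_j\,(2N(E-E_J))^j$, and put $m(x,y)=\sum_j2^{-j}|C_j(x,y)|$. This symmetric kernel dominates $|G_0(x,y;E)|$ on $J$. By Cauchy's formula on $|z-E_J|=\frac1{2N}$ and \eqref{ag1},
\begin{equation}\label{major}
\|m(x,\cdot)\|_{x,d}\lap e^{-N\rho(d/N)},\qquad\text{hence}\qquad\sum_{|y-x|=d}m(x,y)\lap e^{N\ell(d/N)} .
\end{equation}

We use the fractional moment method \cite{AM} in its weak-disorder form \cite{Aizenman}, with the density $p$ of the wells as the small parameter. Let $\Theta=W-WGW$, so that
\begin{equation}\label{resolvent}
G=G_0-G_0\Theta G_0,\qquad\Theta G_0=WG,\qquad G_0\Theta=GW .
\end{equation}

\begin{lemma}[Decoupling]\label{decouple}
There is $\kappa\approx p$ such that, for every $y$ and every seminorm $\|\cdot\|_\circ$,
\[
\EE_y\|W(y)Ge_y\|_\circ^s\le\kappa\,\EE_y\|Ge_y\|_\circ^s,\qquad\EE_y|\Theta(y,y)|^s\le\kappa .
\]
Here $\EE_y$ is the average over $W(y)$ alone.
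\end{lemma}

\begin{proof}
Write $w=W(y)$, let $G'$ be the resolvent for $w=0$, and put $a=G'(y,y)$. Then $\Theta(y,y)=w/(1+aw)$ and $wGe_y=\Theta(y,y)G'e_y$. We have $|\Theta(y,y)|\le2|w|$ if $|aw|\le\frac12$, and $|\Theta(y,y)|\le2w^2/|w+1/a|$ otherwise. Apart from an atom at zero, $w$ has a density bounded by $Cp\,e^{-c|w+V(y)-E_1|}$. Hence $\EE_y|\Theta(y,y)|^s\le CN^2p$. Finally, $(1-p)\|G'e_y\|_\circ^s\le\EE_y\|Ge_y\|_\circ^s$.
\end{proof}

For $0<r\le1$, split $G_0=\Gn+\Gf$ into near and far parts, where $\Gn$ consists of the entries with $|x-y|\le rN$. Define
\begin{gather*}
n(x,y)=m(x,y)^s\,1_{|x-y|\le rN},\qquad\omega=\kappa\max_x\sum_yn(x,y),\\
f(x)=\big\langle\Gf e_x,\,(|W|+W|G|W)\,\Gf e_x\big\rangle,
\end{gather*}
where $|G|=(G^2)^{1/2}$. By the spectral theorem there are real vectors $a_x,b_x$ with
\begin{equation}\label{factor}
(\Gf\Theta\Gf)(x,y)=\langle a_x,b_y\rangle,\qquad\|a_x\|^2,\ \|b_x\|^2\le f(x).
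\end{equation}
We claim that, uniformly in $r$,
\begin{equation}\label{nearfar}
\omega\lap p\exp\big(N\max_{t\le r}\ell(t)\big),\qquad\EE_Jf(x)^s\lap p\,e^{-2N\rho(r)} .
\end{equation}
The first bound follows from \eqref{major} and H\"older's inequality. For the second, let $(\lambda_i,\psi_i)$ be the eigenpairs of $H$. For a vector $v$ independent of $E$,
\[
\Av_{E\in J}\langle v,|G|v\rangle^s\le\sum_i|\langle v,\psi_i\rangle|^{2s}\Av_{E\in J}|\lambda_i-E|^{-s}\le CN2^{\delta N}\|v\|^{2s}.
\]
Apply this with $v=Wv_j$, where $v_j$ is the far part of $C_je_x$. We have $\EE\|Wv_j\|^2+\EE\langle v_j,|W|v_j\rangle\lap pe^{-2N\rho(r)}$ uniformly in $j$. Summing the Taylor series proves \eqref{nearfar}.

When $\eps_0<\eps_c$, \eqref{r0} and \eqref{nearfar} allow us to choose $r=r_\delta<r_0$, with $r_\delta\to r_0$ as $\delta\to0$, for which
\begin{equation}\label{critical}
\omega\le\tfrac1{10},\qquad\EE_Jf(x)^s\lap e^{-N\tau(r_0)} .
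\end{equation}

\begin{proposition}[Upper bounds]\label{upper}
Let $\delta$ be small. If $\eps_0>\eps_c$, then $\EE_J\|(G-G_0)e_x\|^s\le e^{-cN}$. If $\eps_0<\eps_c$, then $\EE_J\|Ge_x\|^s\lap e^{N\cD/2}$.
\end{proposition}

\begin{proof}
Put $q=\max_x\EE_J\|Ge_x\|^s$. By \eqref{resolvent} and Lemma \ref{decouple},
\begin{equation}\label{recursion}
\EE_J\|(G-G_0)e_x\|^s\le\omega q+\EE_J\|GW\Gf e_x\|^s .
\end{equation}
If $\eps_0>\eps_c$, take $r=1$. Then $\Gf=0$, and $\omega\lap e^{N(b(\eps_0)-\eps_0^2)/2}$ is exponentially small, by \eqref{maxell}. Since $\|G_0\|\le2N$, we get $q\le4N$, and the first claim follows.

If $\eps_0<\eps_c$, take $r=r_\delta$. By interlacing, $H$ has at most $\operatorname{rank}W$ eigenvalues within $1/N$ of $E_J$. Hence $\EE_J\|G\|^s\le CN(1+p2^N)\lap p2^N$. Since $\|GW\Gf e_x\|^2\le\|G\|f(x)$, \eqref{critical}, \eqref{recursion} and the Cauchy--Schwarz inequality give
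\[
q\lap1+\big(p2^Ne^{-N\tau(r_0)}\big)^{1/2}\approx e^{N\cD/2}.\qedhere
\]
\end{proof}

For the proof of delocalization we need a finer description of $G$. By \eqref{resolvent},
\begin{equation}\label{split}
G=G_0-\Gf\Theta\Gf-\cE,\qquad\cE\coloneqq\Gn WG+GW\Gn-\Gn\Theta\Gn .
\end{equation}
Let $\Av_d$ denote the average over the ordered pairs $(x,y)$ with $|x-y|=d$.

\begin{proposition}[Contribution of the near wells]\label{error}
Let $\eps_0<\eps_c$, fix $r\in(0,r_0)$, and let $\delta$ be small. Whenever $\binom Nd\ge e^{Nh(r_0)}$,
\[
\EE_J\Av_d|\cE(x,y)|^s\lap e^{-N(\tau(r_0)+\ell(r_0)-\ell(r))}.
\]
\end{proposition}

\begin{proof}
For a kernel $k\ge0$, let $[k]$ be the supremum of $\sum\pi(x,y)k(x,y)$ over all $\pi$ with $\sum\pi\le1$ and $0\le\pi\le2^{-N}e^{-Nh(r_0)}$. This quantity is monotone and subadditive, and dominates $\Av_dk$. Since $\kappa n$ has row and column sums at most $\omega$, both $[\kappa nk]$ and $[\kappa kn]$ are at most $\omega[k]$.

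Use the second bound in \eqref{major} at distances up to $r_0N$, and the first one with the Cauchy--Schwarz inequality at larger distances. This gives $[m]\lap e^{-N\tau(r_0)}$, and so $[m^s]\lap e^{-N\tau(r_0)}$ by Jensen's inequality.

Put $g(x,y)=\EE_J|G(x,y)|^s$. Two applications of Lemma \ref{decouple} give $\EE_J|\Theta(x,y)|^s\le\kappa^2g(x,y)$ for $x\ne y$. So, entry by entry,
\[
\EE_J|\cE|^s\le\kappa ng+\kappa gn+\kappa n^2+\kappa^2ngn ,
\]
where the products on the right are matrix products. If $\omega\le1$, it follows that
\begin{equation}\label{errorbound}
\big[\EE_J|\cE|^s\big]\le\omega\big(3[g]+[m^s]\big).
\end{equation}
First use this with the radius $r_\delta$. By \eqref{split}, \eqref{factor} and \eqref{critical},
\[
[g]\le2[m^s]+\max_x\EE_Jf(x)^s+\tfrac3{10}[g],
\]
and hence $[g]\lap e^{-N\tau(r_0)}$. Now use \eqref{errorbound} with the given radius $r$, for which $\omega\lap e^{-N(\ell(r_0)-\ell(r))}$.
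\end{proof}

\section{Delocalization}\label{deloc}

Let $\bP$ be the joint law of $V$, $W$ and an independent uniform energy $E\in I$. Let $H^x$ be the restriction of $H$ to $Q\setminus\{x\}$. The Schur complement formula reads
\begin{equation}\label{schur}
G(x,x)^{-1}=U(x)-E-\Sigma_x(E),\qquad\Sigma_x(E)=\langle Te_x,(H^x-E)^{-1}Te_x\rangle .
\end{equation}
We shall use Boole's identity: if $\nu$ is a positive measure with finite support, then $|\{E:|\int(\lambda-E)^{-1}d\nu(\lambda)|>t\}|=2\nu(\mathbb R)/t$. It implies that
\begin{equation}\label{selfenergy}
\Sigma_x(E)-\Gamma^2N/|E|\to0\quad\text{in $\bP$-probability.}
\end{equation}
Indeed, the spectral measure of $H^x$ at $Te_x$ has mass $\Gamma^2N$ and expected second moment $O(N^2)$. So its part outside $[-N^{2/3},N^{2/3}]$ has expected mass $o(N)$, and contributes $o(1)$ to $\Sigma_x$ in probability. The remaining part contributes $\Gamma^2N/|E|+o(1)$.

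For $L\ge1$, consider the set of configurations that are localized to within a factor $L$:
\[
\cX=\big\{x:\ \|Ge_x\|\le L,\ \ |U(x)|\le N^{2/3},\ \ |\Sigma_x(E)|\le N^{2/3}\big\}.
\]
We first show that the tunnelling between such configurations must be weak, since otherwise there would be too many resonances. This is a version of the mechanism of resonant delocalization found by Aizenman and Warzel \cite{AW}.

\begin{lemma}[Counting resonances]\label{count}
For every $E\in I$ and $x\in Q$,
\[
\EE\sum_{y\ne x}|G(x,y)|\,1_{x,y\in\cX}\lap L^3/p .
\]
\end{lemma}

\begin{proof}
Put $L'=N^2L$, and let $\mathcal A_y$ be the event that $|G(x,y)|\ge L'$ and $\|Ge_x\|\le N^2LL'$. At most $N^4L^2$ of these events can occur at once.

Suppose that $x,y\in\cX$, so that $1\le|G(y,y)|^{-1}\le CN$. Change $U(y)$ to $t$, and call the new resolvent $G'$. By \eqref{schur} and the resolvent identity,
\[
G'(x,y)=\frac{G(x,y)}{G(y,y)\,(t-E-\Sigma_y)},\qquad G'e_x=Ge_x-(t-U(y))\,G'(x,y)\,Ge_y .
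\]
Put $\lambda=|G(x,y)|/(L'|G(y,y)|)$, so that $|G(x,y)|/L'\le\lambda\le1$. If $\lambda/2\le|t-E-\Sigma_y|\le\lambda$, then $L'\le|G'(x,y)|\le2L'$ and $\|G'e_x\|\le L+CNLL'$. So the new potential belongs to $\mathcal A_y$. These values of $t$ form a set of measure $\lambda$, on which the density of $U(y)$ is $\gap p$. Conditioning on the potential away from $y$, we obtain
\[
\frac p{L'}\,\EE\,|G(x,y)|1_{x,y\in\cX}\lap\PP(\mathcal A_y).
\]
Now sum over $y$.
\end{proof}

Beyond the resonance radius, the bound in Lemma \ref{count} is smaller than the size of $G_0$ found in Lemma \ref{sharp}. So if $\cX$ were large, the term $\Gf\Theta\Gf$ in \eqref{split} would have to cancel $G_0$ there. The next lemma will exclude this. It says that a kernel of the form \eqref{factor} cannot fall off as abruptly as $G_0$ does.

\begin{lemma}[Slow variation]\label{slow}
Fix $0<t_0<\frac14$. There is $C$ with the following property. Let $R(x,y)=\langle a_x,b_y\rangle$ for real vectors of norm at most $1$, and put $\varphi(d)=\Av_dR$. Let $0<\gamma\le1/C$, let $d'$ be even, and let $t_0\le d'/N\le t\le\frac12-t_0$. If $|\varphi(d)|\le e^{-\gamma N}$ for all even $d\in[tN,N/2]$, then
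\[
|\varphi(d')|\le\exp\Big(-\gamma N\big(1-C\gamma-C\sqrt{t-d'/N}\,\big)+o(N)\Big).
\]
\end{lemma}

\begin{proof}
Expand $a$ and $b$ in Walsh characters. By Parseval's identity, $\varphi(d)=\sum_{k=0}^Nc_k\lambda_k(d)$ with $\sum|c_k|\le1$, where
\[
\sum_d\binom Nd\lambda_k(d)z^d=(1-z)^k(1+z)^{N-k}.
\]
The normalized Krawtchouk polynomial $\lambda_k$ has degree $k$ in $d$, and $\lambda_{N-k}(d)=\lambda_k(d)$ for even $d$. For $k\le N/2$ and $0<r=d/N\le\frac12$, Cauchy's estimate on $|z|=r/(1-r)$, applied to $(1-z^2)^k(1+z)^{N-2k}$, gives
\[
|\lambda_k(d)|\le(N+1)\big(r^2+(1-r)^2\big)^k\le(N+1)e^{-rk}.
\]
Hence, on the even integers in $[t_0N,N/2]$, $\varphi$ is within $(N+1)e^{-\gamma N}$ of a real polynomial $P$ of degree at most $k_0=\lceil\gamma N/t_0\rceil$.

A theorem of Coppersmith and Rivlin \cite{CR} states that a real polynomial of degree $k\le M$ that is bounded by $1$ on $\{0,1,\dots,M\}$ is bounded by $Ce^{Ck^2/M}$ on $[0,M]$. So $|P|\le CNe^{-\gamma N+C\gamma^2N}$ on the convex hull of the even integers in $[tN,N/2]$. By Chebyshev's extremal inequality, passing from this interval to $d'$ costs at most a factor $\exp(Ck_0\sqrt{t-d'/N+2/N})$.
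\end{proof}

\begin{proposition}[Lower bound]\label{lower}
Let $\eps_0<\eps_c$. There is $\sigma>0$ such that $\bP(\|Ge_x\|\le e^{\sigma N})\to0$ for all sufficiently small $\delta$.
\end{proposition}

\begin{proof}
\emph{Step 1: parameters.} Let $\eta>0$ be small, depending only on $\Gamma$ and $\eps_0$. We choose $\delta$ afterwards. Define $r_1<r_0<r_2<r_3<\frac12$ by
\[
\ell(r_1)=\ell(r_0)-\eta,\qquad\tau(r_2)=\tau(r_0)+\eta/10,\qquad\ell(r_3)=\ell(r_0)+\eta .
\]
Since $\tau'\ge\ell'>0$, this is possible, $\tau(r_3)\ge\tau(r_0)+\eta$, and $r_3-r_1=O(\eta)$. Put
\[
\sigma=\tfrac14(\ell(r_2)-\ell(r_0))\le\eta/40,\qquad\alpha=2\rho(r_0)-2\rho(r_1)=O(\eta).
\]
The constants in $O(\cdot)$ depend only on $\Gamma$ and $\eps_0$. We take $L=e^{\sigma N}$ in the definition of $\cX$, and $r=r_1$ in \eqref{split}.

Let $\pi$ be the law of two independent uniform points of a sphere with uniformly random center and radius $\lfloor aN\rfloor$, where $2a(1-a)=r_2$ and $a<\frac12$. Their distance is even, and equals $r_2N+o(N)$ with probability $1-o(1)$. Given the distance, the pair is uniform. By the Cauchy--Schwarz inequality, $\pi(\cY\times\cY)\ge(2^{-N}|\cY|)^2$ for every $\cY\subset Q$.

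\emph{Step 2: a likely event.} We apply Markov's inequality to \eqref{nearfar}, Proposition \ref{error}, Lemma \ref{count} and Lemma \ref{sharp}. There is a number $\Lambda\approx e^{-N(\tau(r_0)-\alpha)}$ such that, with $\bP$-probability $1-o(1)$, the potential $V$ is regular, $E$ lies in a good interval, and the following hold.
\begin{itemize}
\item[(a)] $f(x)\le\Lambda$ for all but $o(2^N)$ configurations $x$.
\item[(b)] For all $d$ with $(r_0+r_2)/2\le d/N\le\frac12$,
\begin{gather*}
\Av_d|\cE(x,y)|^s\lap e^{-N(\tau(r_0)+\eta)},\\
\Av_d|G(x,y)|1_{x,y\in\cX}\lap e^{N(3\sigma+\ell(r_0)-\ell(d/N)-\tau(d/N))}.
\end{gather*}
\item[(c)] $|G_0(x,y)|\gap e^{-N\tau(r_2)}$ outside a set of pairs of $\pi$-measure $o(1)$.
\end{itemize}
Fix $\theta>0$. We claim that $|\cX|<\theta2^N$ on this event when $N$ is large. By symmetry this implies that $\bP(x\in\cX)\to0$, and the proposition then follows from \eqref{selfenergy}.

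\emph{Step 3: the screening kernel.} Suppose that $|\cX|\ge\theta2^N$, and let $\cY=\{x\in\cX:f(x)\le\Lambda\}$. Define $R=\Lambda^{-1}1_\cY\Gf\Theta\Gf1_\cY$. By \eqref{factor}, $R$ has the form required in Lemma \ref{slow}, and in particular $|R|\le1$. The entrywise square of $R$ has this form too, as one sees by taking tensor squares of the vectors.

Let $R_0$ be the kernel $\Lambda^{-1}1_\cY G_01_\cY$, with its values truncated to $[-1,1]$. By \eqref{split},
\[
|R-R_0|\le1_{\cY\times\cY}\big(|G|/\Lambda+2|\cE/\Lambda|^s\big)
\]
entry by entry. Since $\Av_d|G_0(x,y)|\lap e^{-N\tau(d/N)}$ by \eqref{major}, property (b) gives
\begin{equation}\label{small}
\Av_d|R|\lap e^{-(\alpha+\eta)N}\qquad(r_3N\le d\le N/2).
\end{equation}
By (a), (c) and Step 1, there is an even $d'=r_2N+o(N)$ such that a fraction at least $\theta^2/2$ of the pairs at distance $d'$ lie in $\cY\times\cY$ and satisfy the bound in (c). Using (b) once more, we find
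\begin{equation}\label{large}
\Av_{d'}|R_0|\gap e^{-(\alpha+\eta/10)N},\qquad\Av_{d'}|R-R_0|\lap e^{-(\alpha+\eta/10+\sigma)N}.
\end{equation}

\emph{Step 4: contradiction.} We distinguish two cases.

If $r_0<r_*$, take $\eta$ so small that $r_2<r_*$, and put $\varphi(d)=\Av_dR$. By \eqref{ag2} and the Cauchy--Schwarz inequality,
\[
\Av_{d'}(R_0)_-\lap e^{-(\alpha+\eta/10)N}e^{-N(\rho(1/2)-\rho(r_2))},
\]
and $\rho(\frac12)>\rho(r_2)$. For small $\delta$, \eqref{large} therefore gives $\varphi(d')\gap e^{-(\alpha+\eta/10)N}$.

If $r_0\ge r_*$, then $\rho'(r_0)=0$, so we may take $\eta$ small enough that $\alpha\le\eta/10$. Put $\varphi(d)=\Av_dR(x,y)^2$. Then \eqref{large} gives
\[
\varphi(d')\ge(\Av_{d'}|R|)^2\gap e^{-2(\alpha+\eta/10)N}\ge e^{-(\alpha+3\eta/10)N}.
\]

Put $\gamma=\alpha+9\eta/10$, and take $\delta$ small in terms of $\eta$. In both cases $\varphi(d')\ge e^{-(\gamma-\eta/2)N}$, while $|\varphi(d)|\le e^{-\gamma N}$ for $r_3N\le d\le N/2$, by \eqref{small}. But $\gamma$ and $r_3-r_2$ are $O(\eta)$, so Lemma \ref{slow} gives
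\[
\varphi(d')\le e^{-(\gamma-O(\eta^{3/2}))N+o(N)} .
\]
This is a contradiction if $\eta$ is small enough.
\end{proof}

\section{The proof of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
We pass from resolvents to eigenvectors by spectral averaging, as in \cite{SW}. Write $x=x_0$. Let $\psi_E$ be the normalization of the vector $e_x-(H^x-E)^{-1}Te_x$. It does not depend on $U(x)$, it is proportional to $G(E)e_x$ for almost every $E$, and $\psi_E(x)^{-2}=1+\Sigma_x'(E)$.

When $U(x)=t$, the eigenvectors that do not vanish at $x$ are the $\psi_E$ with $E+\Sigma_x(E)=t$. Let $\mu_t$ be the spectral measure of $H$ at $e_x$ in this case. A change of variables gives $\int\mu_t(B)\,dt=|B|$ for every Borel set $B$. Moreover, $\mu_t$ has mean $t$ and variance $\Gamma^2N$, so all but $o(1)$ of its mass is within $N^{2/3}$ of $t$. It follows that any property of $(E,\psi_E,\Sigma_x(E))$ that has $\bP$-probability $1-o(1)$ holds typically for $|\eps-\eps_0|\le\delta/2$. By compactness, it suffices to verify the three assertions for $\psi_E$, for each $\eps_0\in\cI$ and a suitable $\delta$.

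With $\bP$-probability $1-o(1)$, the potential $V$ is regular and $E$ lies in a good interval. If $\eps_0>\eps_c$, Proposition \ref{upper} shows that $\|Ge_x-G_0e_x\|\le e^{-cN}$ with $\bP$-probability $1-o(1)$. By \eqref{ag3}, the vector $(V(x)-E)Ge_x$ is then within $CN^{-1/2}$ of $e_x$. Together with \eqref{ag1}, this proves (i).

Let $\eps_0<\eps_c$, and let $\sigma$ be as in Proposition \ref{lower}. Let $B$ be the ball of radius $rN$ about $x$, where $0<r<\frac12$ and $h(r)\le\sigma/3$. By Boole's identity and polarization, $|\{E:|G(x,y)|>t\}|\le C/t$. So with $\bP$-probability $1-o(1)$ we have $|G(x,y)|\le|B|$ for all $y\in B$, and hence $\|1_BGe_x\|\le|B|^{3/2}\le e^{\sigma N/2}$. Proposition \ref{lower} now gives $\|1_B\psi_E\|\le e^{-\sigma N/2}$, which proves (ii).

Finally, $|G(x,x)|\ge c/N$ with $\bP$-probability $1-o(1)$, by \eqref{schur} and \eqref{selfenergy}. So Proposition \ref{upper} gives $\psi_E(x)^2=G(x,x)^2/\|Ge_x\|^2\gap e^{-N\cD}$ with $\bP$-probability $1-o(1)$. Taking $\delta$ small in terms of $\zeta$ proves (iii).
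\end{proof}

\begin{proof}[Proof of Corollary \ref{gibbs}]
Let $Z=\tr e^{-\beta H}$ and $Z_0=\sum_xe^{-\beta U(x)}$. We use two known limits in probability. For $\beta<\sqrt{2\log2}$ one has $Z_0/\EE Z_0\to1$ \cite{BKL}. If also $\log\cosh(\beta\Gamma)<\beta^2/2$, then $Z/Z_0\to e^{\Gamma^2}$ \cite{MW2}.

Fix $\zeta'>0$. Call a pair $(x,\psi)$ \emph{good} if $\beta(U(x)-E_\psi)\ge\Gamma^2-\zeta'$ and $\psi(x)^2$ satisfies the bounds in (i) or (ii) of the corollary, as appropriate. By symmetry and Gaussian tilting, the quantity
\[
\frac1{\EE Z_0}\,\EE\sum_{(x,\psi)\text{ not good}}\psi(x)^2e^{-\beta U(x)}
\]
is the probability that $(x_0,\psi)$ is not good in the setting of Definition \ref{typical}, with $\eps$ Gaussian of mean $\beta$ and variance $1/N$. We have $U(x_0)-E_\psi=\Sigma_{x_0}(E_\psi)$, which by \eqref{selfenergy} is typically $\Gamma^2/\eps+o(1)$. By Theorem \ref{main}, applied on an interval slightly larger than $\cI$, the displayed quantity therefore tends to zero in $L^1(\cI,d\beta)$. Hence, in probability with respect to $U$ and a uniform $\beta\in\cI$,
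\[
\frac1Z\sum_{(x,\psi)\text{ good}}\psi(x)^2e^{-\beta E_\psi}\ge\frac{e^{\Gamma^2-\zeta'}}Z\sum_{(x,\psi)\text{ good}}\psi(x)^2e^{-\beta U(x)}\longrightarrow e^{-\zeta'} .
\]
Since $\zeta'$ is arbitrary, the Gibbs average of the mass of $\psi^2$ on the configurations satisfying the stated bounds tends to one. Both assertions follow.
\end{proof}

\end{document}
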